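\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conjecture}{Topological slice-ribbon conjecture}
\newtheorem*{cassongordon}{Theorem 5.1 of~\cite{CG}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Existence and uniqueness of homotopy-ribbon disks]{Failure of existence and uniqueness of homotopy-ribbon disks for knots modeled on the square knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a knot in $S^3$ that has, up to homotopy, the exterior of a fibered ribbon disk, and is $(n)$-solvable for every $n$, but bounds no topological homotopy-ribbon disk. Hence either the topological slice-ribbon conjecture is false or the solvable filtration has nontrivial intersection. We also construct two smooth homotopy-ribbon disks with the same boundary that have $s$-cobordant exteriors but are not even topologically isotopic. To do so we encode surgery problems and $s$-cobordisms, with arbitrary fundamental group, in knots with the Alexander module of the square knot, and then apply a recent obstruction due to OpenAI.
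\end{abstract}

\maketitle

\section{Introduction}

A knot $K\subset S^3$ is \emph{slice} if it bounds a locally flat disk $D\subset B^4$. We write $W_D$ for the exterior of $D$. Its boundary is the zero-surgery $M_K$.

\begin{definition}
The disk $D$ is \emph{homotopy-ribbon} if $\pi_1M_K\to\pi_1W_D$ is onto. It is \emph{strongly homotopy-ribbon} if it is smooth and $W_D$ is built from handles of index at most two. It is \emph{fibered} if $W_D$ is a bundle over $S^1$.
\end{definition}

Ribbon disks are strongly homotopy-ribbon, and strongly homotopy-ribbon disks are homotopy-ribbon. Fox's slice-ribbon problem has the following topological form.

\begin{conjecture}
Every slice knot bounds a homotopy-ribbon disk.
\end{conjecture}

For fibered knots, Casson and Gordon gave a complete test for the existence of such a disk.

\begin{cassongordon}
A fibered knot in $S^3$ bounds a homotopy-ribbon disk in a homotopy $4$-ball exactly when its closed monodromy extends over a handlebody.
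\end{cassongordon}

The disk they produce is fibered, which raises a problem of uniqueness.

\begin{question}\label{q:fiber}
Must a homotopy-ribbon disk with fibered boundary be fibered?
\end{question}

Miller~\cite{Mi} proved that it is when the disk is ribbon and its bands are transverse to the fibration, for example when it has two minima. For any ribbon disk with fibered boundary, the group of the exterior is free-by-cyclic~\cite{Ko}, and the exterior is homotopy equivalent rel boundary to one of the bundles of Casson and Gordon (compare~\cite[Section 2]{AR}). So their theorem says that a disk exists whenever its homotopy type does, and Question~\ref{q:fiber} asks whether that homotopy type determines the exterior.

Both problems make sense for arbitrary knots. In the topological category they have positive answers when the group of the exterior is $\Z$ or the Baumslag--Solitar group $BS(1,2)$. Existence is due to Freedman (see~\cite{FQ}) and Friedl--Teichner~\cite{FT}, and uniqueness to Conway--Powell~\cite{CP}. Conway~\cite{Con} showed that the same would hold for any classical knot group that is good in the sense of Freedman. Without goodness, he obtained uniqueness up to $s$-cobordism.

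We show that existence and uniqueness both fail for the trefoil group.

\begin{definition}
A knot $K$ is \emph{modeled on} a knot $J$ if there is a degree one map $M_K\to M_J$ inducing an isomorphism on homology with coefficients in $\Z[\pi_1M_J]$.
\end{definition}

A knot is modeled on the unknot exactly when its Alexander polynomial is one. Such a knot bounds a homotopy-ribbon disk, unique up to isotopy, by the results just quoted.

The first nontrivial fibered ribbon knot is the square knot $Q$. It bounds a fibered ribbon disk whose exterior $W_Q$ is the product of the trefoil exterior with an interval. If $K$ is modeled on $Q$, then the composite $M_K\to M_Q\subset W_Q$ makes $(W_Q,M_K)$ a Poincar\'e pair. Up to homotopy, $K$ has the exterior of a fibered ribbon disk.

\begin{theorem}\label{thm:exist}
There is a knot $K\subset S^3$ that is modeled on $Q$ and is $(n)$-solvable for every $n$, but bounds no homotopy-ribbon disk in any topological homology $4$-ball.
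\end{theorem}

Here $(n)$-solvability is in the sense of Cochran, Orr and Teichner~\cite{COT}. The Casson--Gordon sliceness obstructions and the higher-order obstructions of~\cite{COT} all vanish on such a knot. The knot $K$ is either slice or not, so we obtain the following.

\begin{corollary}\label{cor:dichotomy}
At least one of these two statements is false.
\begin{enumerate}
\item Every topologically slice knot is homotopy-ribbon.
\item Every knot that is $(n)$-solvable for all $n$ is topologically slice.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:unique}
There is a knot modeled on $Q$ that bounds two smooth, strongly homotopy-ribbon disks in $B^4$ with the following properties. Their exteriors are homotopy equivalent to $W_Q$ and are smoothly $s$-cobordant rel boundary. The disks are not topologically isotopic rel boundary.
\end{theorem}

These differ from Hayden's exotic disks~\cite{Ha}, which are distinct smoothly but isotopic topologically.

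We deduce both theorems from a general encoding result. A \emph{hyperbolic family} is the system of immersed spheres that one wishes to remove in an unobstructed surgery problem; see Definition~\ref{def:family}.

\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item[(a)] Let $X$ be a compact connected oriented $4$-manifold containing a hyperbolic family of $k$ pairs. There is a knot $K$, modeled on $Q$ and $(n)$-solvable for every $n$, with the following property. If $K$ is homotopy-ribbon in some homology $4$-ball, then there is a compact oriented $4$-manifold $X'$ with
\[
\partial X'=\partial X,\qquad \pi_1X'\cong\pi_1X,\qquad \chi(X')=\chi(X)-2k,
\]
where the isomorphism is compatible with the inclusions of the boundary.
\item[(b)] Let $V_a$ and $V_b$ be compact connected oriented $4$-manifolds that are topologically $s$-cobordant rel boundary. There is a knot modeled on $Q$ bounding smooth, strongly homotopy-ribbon disks $D_a,D_b\subset B^4$, whose exteriors are homotopy equivalent to $W_Q$ and smoothly $s$-cobordant rel boundary, with the following property. If $D_a$ and $D_b$ are topologically isotopic rel boundary, then $V_a$ and $V_b$ are homeomorphic rel boundary.
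\end{enumerate}
\end{theorem}

Casson and Freedman~\cite{CF} reduced surgery to slicing problems for links, in which the number of components is unbounded and the group of the disk exterior is required to be free. Theorem~\ref{thm:main}(a) uses a single knot and puts no condition on the group. The difficulty is to recover the original problem from an unknown disk. The square knot has infinitely many fibered disks~\cite{MZ}, and the recovery has to work for all of their groups at once.

\begin{remark}
Theorem~\ref{thm:main} uses only classical results. To pass from it to Theorems~\ref{thm:exist} and~\ref{thm:unique} we need an unsolvable surgery problem and a nontrivial $s$-cobordism. These come from the recent preprint~\cite{OA2}, which builds on the failure of disk embedding for free groups (see~\cite{OA1}). We quote what we need as Theorem~\ref{thm:input} and do not reprove it.

We do not decide which half of Corollary~\ref{cor:dichotomy} fails. We also do not answer Question~\ref{q:fiber} itself, since our construction does not keep the knot fibered.
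\end{remark}

\subsection*{Outline}
\begin{itemize}
\item Section~\ref{sec:families} collects the facts we use about immersed spheres, and states the result of~\cite{OA2}.
\item Section~\ref{sec:blocks} encloses any hyperbolic family in a block that can be tied into a knot in $S^3$.
\item Section~\ref{sec:group} constructs the free subgroup along which the block is tied.
\item Section~\ref{sec:proofs} proves Theorems~\ref{thm:main}, \ref{thm:exist} and~\ref{thm:unique}.
\item Section~\ref{sec:questions} lists some problems left open.
\end{itemize}

\section{Hyperbolic families of spheres in $4$-manifolds}\label{sec:families}

Manifolds are topological, compact, connected and oriented unless we say otherwise. We use topological transversality, immersions and normal bundles as in~\cite[Chapters 8 and 9]{FQ}. The equivariant intersection and self-intersection numbers are written $\lambda$ and $\mu$.

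\subsection{Basic definitions}

\begin{definition}\label{def:family}
A \emph{hyperbolic family} of $k$ pairs in a $4$-manifold $X$ is a collection $\cS$ of based, framed, generically immersed spheres $a_1,b_1,\dots,a_k,b_k$ with
\[
\lambda(a_i,b_j)=\delta_{ij},\qquad \lambda(a_i,a_j)=\lambda(b_i,b_j)=0,\qquad \mu(a_i)=\mu(b_i)=0.
\]
We call $a_i$ and $b_i$ \emph{partners}. Apart from one point of each $a_i\cap b_i$, the double points of $\cS$ cancel in pairs. We call these the \emph{surplus} double points.
\end{definition}

A hyperbolic family of $k$ pairs lifts to one of $dk$ pairs in a $d$-fold cover. A subset $A\subset X$ is \emph{negligible} if $\pi_1(X\setminus A)\to\pi_1X$ is an isomorphism. The next two lemmas go back to Casson~\cite{Ca}.

\begin{lemma}\label{lem:casson}
Let $\mathcal F\subset X$ be a finite union of properly immersed spheres and disks. Suppose that for each of them some class in $H_2(X;\Z\pi_1X)$ has intersection number $1$ with it and $0$ with the others. Then finitely many finger moves make $\mathcal F$ negligible. If $\mathcal F=A\cup B$ with $A$ and $B$ each negligible, only finger moves between $A$ and $B$ are needed.
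\end{lemma}

\begin{proof}
The kernel $P$ of $\pi_1(X\setminus\mathcal F)\to\pi_1X$ is normally generated by finitely many meridians. Its abelianization is $H_1(X\setminus\mathcal F;\Z\pi_1X)$, which vanishes by hypothesis. So each meridian is a product of commutators of conjugates of meridians. A finger move imposes any one such commutator as a relation.

In the second case, $P$ is normally generated by the meridians of $A$ alone and also by those of $B$ alone. Thus $P=[P,P]$ is normally generated by mixed commutators.
\end{proof}

\begin{lemma}\label{lem:whitney}
After finger moves, a hyperbolic family $\cS$ is negligible, and its surplus double points are paired by framed immersed Whitney disks $w_j$ with disjoint boundaries and with interiors in $X\setminus\cS$. Moreover, there are framed immersed spheres $t_j$ in $X\setminus\cS$ with
\[
\lambda(t_j,w_l)=\delta_{jl},\qquad \lambda(t_j,t_l)=0,\qquad \mu(t_j)=0.
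\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:casson}, using partners as dual classes. Each sphere of $\cS$ now has a geometric dual. The difference between this dual and the partner has zero intersection with $\cS$, so it comes from $\pi_2(X\setminus\cS)$. We may therefore take the dual to be framed and homotopic to the partner. Choose Whitney disks, correct their framings by boundary twisting, and remove their intersections with $\cS$ by tubing into the duals.

The Clifford torus at one corner of $w_j$ meets $w_j$ once and misses the other Whitney disks. Its fundamental group is generated by meridians. Hence it lifts to the universal cover of $X\setminus\cS$ and defines a class $t_j\in\pi_2(X\setminus\cS)$. These tori are disjoint and have trivial normal bundles, which gives the stated intersection numbers.
\end{proof}

\subsection{Removing a family with cyclic image}

We use two results of Freedman and Quinn.

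\begin{itemize}
\item[(FQ1)] Let $w_j$ be framed immersed disks in a smooth $4$-manifold $Y$, with disjoint embedded boundaries in $\partial Y$ and with dual spheres $t_j$ as in Lemma~\ref{lem:whitney}. Let $\psi\colon\pi_1Y\to\Z$ be a homomorphism. Then the framed boundaries of the $w_j$ bound mutually disjoint immersed disks whose double point loops lie in $\ker\psi$.
\item[(FQ2)] Let $\cS\subset X$ be a hyperbolic family of $k$ pairs such that every loop in $\cS$ is null-homotopic in $X$. Then $X$ is $s$-cobordant rel boundary to a manifold of the form $X'\mathbin{\#}k(S^2\times S^2)$.
\end{itemize}

Statement (FQ1) is the stage of the proof of the disk embedding theorem at which goodness is used. The disks are traded for disjoint capped gropes, to which the $\pi_1$-null disk lemma for $\Z$ is applied; see~\cite[Sections 2.9, 3.3 and 5.1]{FQ} and~\cite[Chapters 16, 17 and 19]{DET}. Statement (FQ2) is~\cite[Theorem 6.1]{FQ}; see also~\cite{KQ}.

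\begin{proposition}\label{prop:cyclic}
Let $N_1,\dots,N_s$ be disjoint codimension zero submanifolds of the interior of $X$, each with a smooth structure and a hyperbolic family, with $k$ pairs in total. If each map $\pi_1N_j\to\pi_1X$ factors through $\Z$, then $X$ is $s$-cobordant rel boundary to some $X'\mathbin{\#}k(S^2\times S^2)$.
\end{proposition}

\begin{proof}
In each $N_j$, apply Lemma~\ref{lem:whitney}, and then apply (FQ1) in the exterior of the spheres. We obtain disjoint framed immersed Whitney disks whose double point loops are trivial in $\pi_1X$. Perform the Whitney moves along them.

Distinct pairs are now disjoint, and partners meet once. The remaining double points are self-intersections, whose loops are conjugates of double point loops of the Whitney disks. Thus (FQ2) applies.
\end{proof}

\subsection{Manifolds whose boundary carries the fundamental group}

The following is a standard use of $L^2$-Betti numbers; compare~\cite[Chapters 2 and 3]{Hi}.

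\begin{lemma}\label{lem:acyclic}
Let $W$ be a $4$-manifold with connected nonempty boundary such that $\pi_1\partial W\to\pi_1W$ is onto. Let $\pi_1W\to G$ be an epimorphism onto an infinite group, with perfect kernel. If $\chi(W)=-b_1^{(2)}(G)$, then $H_i(W;\Z G)=0$ for $i>0$, and $G$ has cohomological dimension at most two.
\end{lemma}

\begin{proof}
For every $\Z G$-module $A$ and every $i\geq3$, duality gives $H^i(W;A)\cong H_{4-i}(W,\partial W;A)=0$. Hence $C_*(W;\Z G)$ is chain homotopy equivalent to a complex $P_2\to P_1\to P_0$ of finitely generated projective modules~\cite{Wa}.

The kernel is perfect, so $H_1(W;\Z G)=0$. The zeroth and first $L^2$-Betti numbers of the complex are therefore those of $G$. By the hypothesis on $\chi(W)$, the second one vanishes. So $P_2\to P_1$ is injective after tensoring with $\ell^2G$, and hence injective. The complex is thus a projective resolution of $\Z$.
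\end{proof}

In particular, such a $W$ is aspherical if $\pi_1W$ is free of rank $r\geq1$ and $\chi(W)=1-r$.

The next statement is the proposition entitled ``Parity chamber data'' in~\cite[Section 3]{OA2}, with homotopy equivalences of aspherical spaces expressed in terms of fundamental groups.

\begin{theorem}[OpenAI~\cite{OA2}]\label{thm:input}
There is a smooth $4$-manifold $Z$ with connected boundary $S$, and an epimorphism $w\colon\pi_1Z\to\Z$, with the following properties. The group $\pi_1Z$ is free and nonabelian, and $\pi_1S\to\pi_1Z$ is onto. The manifold $Z$ is homotopy equivalent to the wedge of a finite graph with the spheres of a hyperbolic family.

Let $Z_d$ be the $d$-fold cyclic cover determined by $w$, and let $S_d=\partial Z_d$. Call an aspherical $4$-manifold $V$ with $\partial V=S_d$ a \emph{marked filling} if $\pi_1S_d\to\pi_1V$ is onto and has the same kernel as $\pi_1S_d\to\pi_1Z_d$. Then $S_2$ has a marked filling, and $S_d$ has none for odd $d\geq3$.
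\end{theorem}

The second half of the following proof is the translation argument of~\cite[Section 2]{OA2}, adapted to manifolds with boundary.

\begin{corollary}\label{cor:input}
There are two $4$-manifolds that are $s$-cobordant rel boundary but not homeomorphic rel boundary.
\end{corollary}

\begin{proof}
Let $V$ be a marked filling of $S_2$. Let $V'$ be the same manifold, with its boundary identification changed by the deck involution $\delta$ of $S_2$. This is again a marked filling, so $V'$ and $V$ are homotopy equivalent rel boundary.

The usual surgery argument makes them $s$-cobordant, exactly as in~\cite[Section 2]{Con}. The Whitehead group of a free group vanishes. Since $H^2(V,\partial V;\Z/2)=0$, the normal invariant is detected by the signature and is zero. Finally, every element of $L_5(\Z\pi_1V)$ is realized by a normal invariant of $V\times I$~\cite{Cap}.

Suppose that $\delta$ extends to a homeomorphism of $V$. Let $\widetilde V$ be the infinite cyclic cover given by $w$, and let $t$ generate the deck group of $\partial\widetilde V\to S$. The deck group of $\widetilde V\to V$ has a generator $T$ extending $t^2$, and our homeomorphism has a lift $f$ extending $t$. The lifts $fT$ and $Tf$ agree on the boundary, so they are equal.

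Choose a proper map $\tau\colon\widetilde V\to\mathbb R$ with $\tau\circ T=\tau+1$. Then $\tau\circ f-\tau$ is $T$-invariant and so bounded. For large $r$, the map $T^rf$ therefore raises $\tau$ by at least $1$ and by at most a constant. It generates a free, proper, cocompact action, and the quotient is a marked filling of $S_{2r+1}$. This contradicts Theorem~\ref{thm:input}.
\end{proof}

\section{Building blocks}\label{sec:blocks}

\begin{definition}\label{def:block}
A \emph{block} is a smooth $4$-manifold $N$, with a hyperbolic family of $k$ pairs and a handlebody $U\subset\partial N$ of genus $m\geq2$, satisfying two conditions.
\begin{enumerate}
\item The handlebody and the spheres give a homotopy equivalence $U\vee\bigvee^{2k}S^2\to N$.
\item There is an embedding $U\subset\partial B^4$ for which $B^4\cup_UN$ is diffeomorphic to a punctured $\#^k(S^2\times S^2)$.
\end{enumerate}
\end{definition}

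Thus $\pi_1N\cong\pi_1U$ is free of rank $m$, and $\chi(N)=1-m+2k$. Blocks are variants of the models in~\cite{CF}. We need to control the fundamental group of the complement as well.

\begin{lemma}\label{lem:block}
After finger moves, any hyperbolic family in $X$ is the family of a negligible block $N$ in the interior of $X$.

Suppose in addition that the $a_i$ are disjointly embedded with negligible union, and likewise the $b_i$. Then the finger moves can be taken to be isotopies of $\bigcup b_i$. Let $N_a$ and $N_b$ be the results of surgering $N$ along the $a_i$ and along the $b_i$, respectively. For $*=a,b$, the manifold $N_*$ is built from handles of index at most two, the inclusion $U\subset N_*$ is a homotopy equivalence, and $B^4\cup_UN_*$ is diffeomorphic to $B^4$.
\end{lemma}

\begin{proof}
Take $w_j$ and $t_j$ from Lemma~\ref{lem:whitney}. Tubing $w_j$ into $\pm t_l$ changes the integer intersection number of $w_j$ with $w_l$ by $\pm1$. For $l=j$ it changes the signed number of self-intersections of $w_j$ by $\pm1$. It changes no other such number and no framing. So we may arrange that all these integers vanish.

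Apply Lemma~\ref{lem:casson} to the $w_j$ in the exterior of $\cS$, with the $t_j$ as dual classes. This keeps the integers zero and makes $\cS\cup\bigcup w_j$ negligible. Add arcs to make this $2$-complex connected, and two more arcs to ensure $m\geq2$. Let $N$ be a regular neighborhood, with the smooth structure of its plumbing model. Then $N$ is negligible, and $\pi_1\partial N\to\pi_1N$ is onto because $N$ has a $2$-dimensional spine.

Each Whitney circle passes through its own two double points, so attaching $w_j$ cancels one circle in the homotopy type of $\cS$. Double points of the $w_j$ only add circles. Hence $N$ is homotopy equivalent to the wedge of a graph with the spheres of $\cS$. The family is hyperbolic in $N$, since $N$ contains the Whitney disks.

To find $U$, pair the double points of the $w_j$, matching points of opposite sign that involve the same two disks. Choose disjoint Whitney circles for these pairs. They represent part of a free basis of $\pi_1N$. Attach a $2$-handle to $N$ along a push-off of each, with the Whitney framing, and call the result $N^+$.

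A regular neighborhood of two sheets and an embedded framed Whitney disk, disjoint from everything else, is also a regular neighborhood of the sheets after the Whitney move together with an arc. Apply this first to the new Whitney disks. This makes the $w_j$ disjoint and embedded. Then apply it to the $w_j$. We find that $N^+$ is a regular neighborhood of $k$ disjoint pairs of framed embedded spheres, partners meeting once, together with arcs. So $N^+$ is a punctured $\#^k(S^2\times S^2)$ with some $1$-handles attached.

Cancel these $1$-handles with further $2$-handles, and isotope their attaching circles into $\partial N$. These circles represent a basis of $\pi_1N^+$. Sliding them over the earlier $2$-handles multiplies them by arbitrary conjugates of the earlier attaching circles. We may therefore assume that all the attaching circles together, with suitable basing arcs in $\partial N$, form a free basis of $\pi_1N$.

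Let $U\subset\partial N$ be a regular neighborhood of these circles and arcs. Attaching the same $2$-handles to $U\times I$ gives a $4$-ball. This verifies both conditions of Definition~\ref{def:block}.

Now assume the additional hypothesis. The last sentence of Lemma~\ref{lem:casson} gives the claim about finger moves. The manifold $N$ is obtained from a neighborhood of $\bigcup a_i$ by attaching handles of index at most two. So $N_a$ is built from such handles.

Whitney moves along the immersed disks $w_j$ turn the $b_i$ into geometric duals for the $a_i$ inside $N$. Thus $\pi_1N_a\cong\pi_1N$. Also $\chi(N_a)=1-m$, so $N_a$ is aspherical by Lemma~\ref{lem:acyclic}.

In $B^4\cup_UN$, the Whitney moves used above isotope the two families to the standard ones in the punctured $\#^k(S^2\times S^2)$. Surgery along either family therefore gives $B^4$. The other claims about $N_b$ follow by symmetry.
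\end{proof}

\section{A free subgroup of the modular group}\label{sec:group}

Let $\Theta=\langle x,y\mid x^2=y^3=1\rangle$. This is the group of automorphisms of the planar trivalent tree that preserve left and right. It acts simply transitively on oriented edges.

The next proposition refines Marshall Hall's theorem on virtual retractions. The point is that $F$ is chosen before $\Delta$.

\begin{proposition}\label{prop:retract}
For each $m\geq2$ there is a free subgroup $F\subset[\Theta,\Theta]$ of rank $m$ with the following property. Let $\Delta\cong\Z/2*\Z/3$, and let $\Theta\to\Delta$ be a homomorphism that is nontrivial on $x$ and on $y$. Then this homomorphism is injective. Regarding it as an inclusion, there are a finite index subgroup $\Lambda'\subset[\Delta,\Delta]$ containing $F$ and a retraction $r\colon\Lambda'\to F$ such that
\[
r(\Lambda'\cap gFg^{-1})\text{ is cyclic for every }g\in\Delta\setminus\Lambda'.
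\]
\end{proposition}

\begin{proof}
\emph{Step 1: the subgroup.}
Take a finite tree with $m$ leaves whose other vertices are trivalent, and let $c$ be its number of vertices plus two. Attach a loop at each leaf, and choose a cyclic order at every vertex.

Subdivide the $i$th loop. Declare that in going around it one turns left ($L$) or right ($R$) at the new vertices according to the word
\[
RL^{p_i}R\;RL^{q_i}R.
\]
Choose the $2m$ numbers $p_i,q_i$ to be distinct and greater than $c$. Mark the edge between the two consecutive letters $R$. Call the resulting graph $\Gamma$. We refer to the subpaths with turns $RL^{p_i}R$ and $RL^{q_i}R$ as \emph{signatures}.

The universal cover of $\Gamma$ embeds in the planar trivalent tree, respecting turns. This makes $F=\pi_1\Gamma$ a subgroup of $\Theta$. The class of a closed path in the abelianization $\Z/6$ of $\Theta$ is, up to sign, its number of left turns minus its number of right turns. By choosing $p_i$ suitably modulo $6$, we ensure that $F\subset[\Theta,\Theta]$.

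A run of equal turns in a reduced path of $\Gamma$ either lies in one of the stretches $L^{p_i}$, $L^{q_i}$, traversed in some direction, or has length at most $c$. Hence each signature is the only reduced path in $\Gamma$ with its sequence of turns.

\smallskip
\emph{Step 2: translates of the tree of $\Theta$.}
Let $\Delta$ act on its own planar trivalent tree $\cT$. The element $x$ flips an edge, and $y$ rotates about a vertex $v$. Let $\cT_\Theta$ be the union of the $\Theta$-translates of the segment $[v,xv]$.

The equivariant map from the tree of $\Theta$ onto $\cT_\Theta$ is locally injective, hence an embedding. So $\Theta\to\Delta$ is injective, and $\cT_\Theta$ is a subdivided trivalent tree with branch vertices $\Theta v$. Its \emph{long edges} all have the same length, and $\Theta$ acts simply transitively on oriented long edges.

Let $g\in\Delta\setminus\Theta$. We claim that a reduced path $\gamma$ in $\cT_\Theta\cap g\cT_\Theta$ turns the same way at all branch vertices of $\cT_\Theta$ in its interior.

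The stabilizer of $v$ in $\Delta$ is $\langle y\rangle\subset\Theta$, so $\cT_\Theta$ and $g\cT_\Theta$ have no common branch vertex. Let $u,u'$ be consecutive branch vertices of $\cT_\Theta$ in the interior of $\gamma$. Their distance is the length of a long edge. They therefore occupy the same interior position in two long edges of $g\cT_\Theta$, both oriented by $\gamma$. An element of $g\Theta g^{-1}$ carries the first of these oriented edges to the second. It sends $u$ to $u'$ and preserves left and right, which proves the claim.

\smallskip
\emph{Step 3: translates of the tree of $F$.}
Let $\cT_F\subset\cT_\Theta$ be the subdivided universal cover of $\Gamma$. In each long edge lying over a marked edge of $\Gamma$, choose one edge of $\cT$, equivariantly under $F$. Call these the marked edges of $\cT$. They form $m$ orbits, with representatives $e_1,\dots,e_m$. We claim:
\begin{equation}\label{eq:one}
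\text{if }g\in\Delta\setminus F,\text{ then }g\cT_F\text{ contains at most one marked edge.}
\end{equation}

Suppose that $g\cT_F$ contains two. It then contains the path between them, and this path crosses a lift of a whole signature. A signature turns both ways, so $g\in\Theta$ by Step 2. Then $g^{-1}$ carries that lift to a path in $\cT_F$ with the same turns. By Step 1 this is another lift of the same signature. So $fg^{-1}$ fixes an oriented long edge for some $f\in F$, and $g=f$. This proves~\eqref{eq:one}.

\smallskip
\emph{Step 4: the finite cover.}
The group $\Lambda=[\Delta,\Delta]$ is free and acts freely on $\cT$. Consider the set
\[
\mathcal P=\{(i,gF): e_i\subset g\cT_F\}.
\]
It is finite, because $F\backslash\cT_F$ is finite and edge stabilizers are finite. By~\eqref{eq:one}, each double coset $FgF\neq F$ accounts for at most one element of $\mathcal P$.

Products of two finitely generated subgroups of a free group are closed in the profinite topology~\cite{GR}. Hence so are the sets $FgF=F(gFg^{-1})g$ in $\Delta$. Choose a finite index normal subgroup $\Lambda_0$ of $\Delta$, contained in $\Lambda$, so that the finitely many double cosets occurring in $\mathcal P$ have disjoint images in $\Delta/\Lambda_0$. Put $\Lambda'=\Lambda_0F$. Then the double coset $\Lambda'$ accounts for exactly the $m$ pairs $(i,F)$. Every other double coset $\Lambda'gF$ accounts for at most one element of $\mathcal P$.

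Let $\bar e_i$ be the image of $e_i$ in $\Lambda'\backslash\cT$, and consider the map of finite graphs
\[
(\Lambda'\cap gFg^{-1})\backslash g\cT_F\longrightarrow\Lambda'\backslash\cT.
\]
The edges over $\bar e_i$ correspond bijectively to the pairs $(i,g'F)\in\mathcal P$ with $g'\in\Lambda'gF$. For $g=1$, the $i$th marked edge is thus the only edge over $\bar e_i$. For $g\notin\Lambda'$, at most one edge lies over $\bar e_1\cup\dots\cup\bar e_m$.

Collapsing all edges of $\Lambda'\backslash\cT$ other than the $\bar e_i$ defines a homomorphism from $\Lambda'$ to a free group of rank $m$. It is an isomorphism on $F$, and it has cyclic image on $\Lambda'\cap gFg^{-1}$ for $g\notin\Lambda'$. Composing with the inverse of this isomorphism gives $r$.
\end{proof}

\section{Tying a block into the square knot}\label{sec:proofs}

\subsection{The knot}\label{sec:knot}

Let $Y$ be the trefoil exterior, so that $W_Q=Y\times I$ and $M_Q$ is the double of $Y$. The center of $\pi_1Y$ is generated by the class $h$ of a regular Seifert fiber, and $\pi_1Y/\langle h\rangle=\Theta$. This quotient identifies the commutator subgroups of $\pi_1Y$ and $\Theta$.

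Write $\pi=\pi_1M_Q$, and regard $\pi_1Y$ as the subgroup carried by one half of the double. The element $h$ is central in $\pi$ and represents six times a generator of $H_1(M_Q)=\Z$. The six-fold cyclic cover of $M_Q$ is $\Sigma\times S^1$, where $\Sigma$ has genus two and the circle represents $h$. The corresponding cover of $W_Q$ is the product of a handlebody with $S^1$.

Let $(N,U)$ be a block. Identify $\pi_1U$ with the subgroup $F$ of Proposition~\ref{prop:retract}, viewed in the commutator subgroup of $\pi_1Y\subset\pi$.

Start with the embedding $U\subset S^3$ from Definition~\ref{def:block}, placed in a ball missing $Q$. Pushing a handle of $U$ across $Q$ is an isotopy in $S^3$, and it multiplies the class of that handle by a conjugate of a meridian. Meridians generate the knot group. So we can arrange that $U\subset S^3\setminus Q\subset M_Q$ induces the inclusion $F\subset\pi$.

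Define $K$ to be the image of $Q$ in $\partial(B^4\cup_UN)\cong S^3$. This is a form of infection by a string link, as in~\cite{CFT}. Put
\[
C=(M_Q\times I)\cup_UN,
\]
with $N$ attached along $U\times\{1\}$. Then $\pi_1C=\pi$ and $\chi(C)=2k$.

\begin{lemma}\label{lem:modeled}
The manifold $C$ is a cobordism from $M_Q$ to $M_K$. The knot $K$ is modeled on $Q$ and is $(n)$-solvable for every $n$. The map $\pi_1M_K\to\pi$ is onto with perfect kernel.
\end{lemma}

\begin{proof}
Let $M$ be the upper boundary of $C$, and use coefficients $\Z\pi$. Since $M_Q$ is aspherical, both $\widetilde H_*(C)$ and $H_*(C,M_Q)$ are concentrated in degree two, where they are free on the spheres of the block. By duality, $H_*(C,M)$ is the dual module, also in degree two. The intersection matrix of the spheres is invertible, so $H_2(C)\to H_2(C,M)$ is an isomorphism.

It follows that the $\pi$-cover of $M$ is connected and acyclic. Thus $\pi_1M\to\pi$ is onto with perfect kernel. A retraction $C\to M_Q$ restricts to a degree one $\Z\pi$-homology equivalence $M\to M_Q$. The manifold $M$ is an integer surgery on $K$ with $H_1(M)=\Z$, so $M=M_K$.

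Finally, $W_Q\cup_UN$ has boundary $M_K$, and the inclusion is an isomorphism on $H_1$. Its second homology has a basis represented by a hyperbolic family, so it is spin. The spheres lift to every cover. Hence this manifold is an $(n)$-solution for every $n$.
\end{proof}

\subsection{The group of an arbitrary homotopy-ribbon disk}

The next lemma plays the role of the theorem of Casson and Gordon for the knot $K$. The central element $h$ allows a direct proof.

\begin{lemma}\label{lem:group}
Let $W$ be the exterior of a homotopy-ribbon disk for $K$ in a homology $4$-ball. Let $G$ be the fundamental group of $W\cup_{M_K}-C$. Then $\pi\to G$ is onto, and
\[
\Delta=G/\langle h\rangle\cong\Z/2*\Z/3.
\]
The group $\Lambda=[G,G]$ maps isomorphically onto $[\Delta,\Delta]$ and is free of rank two. The elements $x$ and $y$ have nontrivial images in $\Delta$.
\end{lemma}

\begin{proof}
The group $G$ is the pushout of two quotients of $\pi_1M_K$. So $\pi\to G$ is onto, and $\pi_1W\to G$ is onto with perfect kernel. In particular $H_1(G)=\Z$, and $h$ is central of infinite order in $G$. Hence $b_1^{(2)}(G)=0$~\cite[Theorem 7.2]{Lu}.

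Since $\chi(W)=0$, Lemma~\ref{lem:acyclic} shows that $W$ has the $\Z G$-homology of a point and that $G$ has cohomological dimension at most two. The group $\Lambda$ is the image of $\pi_1\Sigma$, so it is finitely generated. Moreover $\Lambda\times\langle h\rangle$ has index six in $G$. Thus $\Lambda$ has cohomological dimension at most one, and it is free by Stallings' theorem~\cite{St}.

If $\Lambda$ were trivial, then $G=\Z$ and $H_2(W,M_K;\Z G)\cong H^2(\Z;\Z G)=0$. The Alexander module of $K$ would vanish. But it is that of $Q$. So $\Lambda\neq1$.

Now $\Delta$ has abelianization $\Z/6$ and commutator subgroup $\Lambda$. The classes of $x$ and $y$ in $\Z/6$ are nonzero. Being finitely generated and virtually free, $\Delta$ is the fundamental group of a finite graph of finite groups~\cite{KPS}. The graph is a tree because the abelianization is finite. The vertex groups embed in $\Z/6$ because $\Lambda$ is torsion-free. We may assume that each edge group is proper in both adjacent vertex groups.

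Suppose that an edge group is nontrivial. Then it has order $p$, and both adjacent vertex groups are $\Z/6$, where $\{p,q\}=\{2,3\}$. Each side of this edge maps onto $\Z/q$, killing the edge group. So $\Delta$ maps onto $(\Z/q)^2$, which is impossible.

Thus $\Delta$ is an infinite free product of finite cyclic groups with abelianization $\Z/6$. It is therefore $\Z/2*\Z/3$, whose commutator subgroup has rank two.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

The idea of passing to a cover in order to expose a link inside a knot comes from covering link calculus; see for example~\cite{CLR}.

Choose a negligible block $N\subset X$ by Lemma~\ref{lem:block}, and form $K$ as in Section~\ref{sec:knot}. Lemma~\ref{lem:modeled} gives the stated properties of $K$. Suppose that $W$ is the exterior of a homotopy-ribbon disk for $K$, and put
\[
W_1=W\cup_{M_K}-C.
\]
This manifold has boundary $M_Q$, fundamental group $G$ and Euler characteristic $2k$. It contains $-N$ in its interior.

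By Lemma~\ref{lem:group}, Proposition~\ref{prop:retract} applies to $\Delta=G/\langle h\rangle$. Take $\Lambda'$ and $r$ from it, and let $n=[\Lambda:\Lambda']$. Then $\Lambda'$ is free of rank $n+1$.

Let $\widehat W_1$ be the $6n$-fold cover of $W_1$ corresponding to $\Lambda'\times\langle h\rangle$. Its boundary is $\widehat\Sigma\times S^1$, where $\widehat\Sigma$ is an $n$-fold cover of $\Sigma$. The components $N_0,\dots,N_s$ of the preimage of $-N$ correspond to the double cosets $\Lambda'gF$ in $\Delta$. They have fundamental groups $\Lambda'\cap gFg^{-1}$. Let $N_0$ correspond to $g=1$, so that it is a copy of $-N$. The other components together contain $(6n-1)k$ hyperbolic pairs.

The closed manifold $\widehat W_1\cup(\widehat\Sigma\times D^2)$ has fundamental group $\Lambda'$ and Euler characteristic $12nk-2n$. By Nielsen's theorem on epimorphisms of free groups, $\ker r$ is normally generated by $n+1-m$ elements of a free basis of $\Lambda'$. Represent these by disjoint circles in $\widehat\Sigma\times D^2$ and surger them. The result is a closed manifold $X_1$ with
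\[
\pi_1X_1=F,\qquad\chi(X_1)=12nk+2-2m.
\]
The map $\pi_1N_0\to\pi_1X_1$ is an isomorphism. For $j\geq1$, the group $\pi_1N_j$ has cyclic image in $F$.

Remove the interiors of $N$ and $N_0$ and glue along $\partial N$, to form
\[
X_2=(X\setminus\operatorname{int}N)\cup_{\partial N}(X_1\setminus\operatorname{int}N_0).
\]
This is an oriented manifold with boundary $\partial X$.

To compute its fundamental group, let $\kappa$ be the kernel of the epimorphism $\pi_1\partial N\to F$. Since $N$ is negligible, the first piece of $X_2$ has fundamental group $\pi_1X$, and $\kappa$ dies there. The quotient of the fundamental group of the second piece by the normal closure of $\kappa$ is $\pi_1X_1=F$. Hence
\[
\pi_1X_2=\pi_1X*_FF=\pi_1X,
\]
compatibly with the boundary. The second piece maps to this group through $F$. So for $j\geq1$ the map $\pi_1N_j\to\pi_1X_2$ factors through $\Z$. Also
\[
\chi(X_2)=\chi(X)+\chi(X_1)-2(1-m+2k)=\chi(X)+12nk-4k.
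\]

By Proposition~\ref{prop:cyclic}, $X_2$ is $s$-cobordant rel boundary to some $X'\mathbin{\#}(6n-1)k\,(S^2\times S^2)$. The manifold $X'$ has the required boundary and fundamental group, and $\chi(X')=\chi(X)-2k$. \qed

\subsection{Proof of Theorem~\ref{thm:main}(b)}

As in the proof of~\cite[Theorem 7.1A]{FQ}, give the $s$-cobordism a handle decomposition with only $2$- and $3$-handles and with identity intersection matrix. The middle level $X$ contains a hyperbolic family satisfying the additional hypothesis of Lemma~\ref{lem:block}. Surgery along the $a_i$ gives $V_a$, and surgery along the $b_i$ gives $V_b$.

Take $N$, $N_a$ and $N_b$ from that lemma. Then $V_*=(X\setminus\operatorname{int}N)\cup N_*$ for $*=a,b$. It is therefore enough to recover a homeomorphism $N_a\cong N_b$ rel boundary.

Form $K$ as in Section~\ref{sec:knot}. The ribbon disk for $Q$ gives a smooth disk $D_*$ in $B^4\cup_UN_*\cong B^4$, with boundary $K$ and exterior
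\[
W_*=W_Q\cup_UN_*.
\]
This exterior is built from handles of index at most two, and $W_Q\subset W_*$ is a homotopy equivalence. The traces of the two surgeries on $N$ form a smooth $s$-cobordism from $N_a$ to $N_b$, since $\lambda(a_i,b_j)=\delta_{ij}$ over $\Z F$. Gluing on $W_Q\times I$ gives an $s$-cobordism from $W_a$ to $W_b$.

Suppose that $D_a$ and $D_b$ are topologically isotopic rel boundary. Then $W_a$ and $W_b$ are homeomorphic rel boundary. Apply Proposition~\ref{prop:retract} with $\Delta=\Theta$, and pass to the covers $\widehat W_*$ corresponding to $\Lambda'\times\langle h\rangle$. Since $\pi_1M_K\to\pi_1W_*$ is onto, these covers are also homeomorphic rel boundary.

The corresponding cover of $W_Q$ is $\mathcal H\times S^1$ for a handlebody $\mathcal H$. Let $U_0,\dots,U_s\subset\partial\mathcal H\times S^1$ be the components of the preimage of $U$, with $U_0$ corresponding to $g=1$. Then $\widehat W_*$ is obtained from $\mathcal H\times S^1$ by attaching a cover $N_{*,j}$ of $N_*$ along each $U_j$, and $N_{*,0}=N_*$. Write $E_j$ for the closure of $\partial N_{*,j}\setminus U_j$.

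Let $A$ be the result of surgering $\partial\mathcal H\times D^2$ along circles that represent part of a free basis of $\Lambda'$ and normally generate $\ker r$. Attach $-N_{a,j}$ to $A$ along $U_j$ for each $j\geq1$, and call the result $A^+$. Glue $A^+$ to $\widehat W_*$ along all of $\partial A^+$ except $U_0$. This gives a manifold $R_*$ with boundary $E_0\cup U_0=\partial N$.

The same $A^+$ is used in both cases, so $R_a\cong R_b$ rel boundary. We finish by showing that $R_*\cong N_*$ rel boundary.

The union $(\mathcal H\times S^1)\cup(\partial\mathcal H\times D^2)=\partial(\mathcal H\times D^2)$ is a connected sum of copies of $S^1\times S^3$. Our surgeries cancel summands, so $(\mathcal H\times S^1)\cup A\cong\#^m(S^1\times S^3)$. A spine of $U_0$ carries a free basis of its fundamental group. Hence the exterior $P$ of $U_0\times I$ is $\natural^m(S^1\times B^3)$. By~\cite{LP}, we may identify $P$ with $U_0\times I$ compatibly with the boundary.

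By construction $R_*=N_*\cup_{U_0}P_*$, where $P_*$ is obtained from $P$ by replacing each $U_j\times I$, for $j\geq1$, with
\[
T_j=N_{*,j}\cup_{E_j}-N_{a,j}.
\]
Here $\pi_1\partial T_j\to\pi_1T_j$ is an isomorphism, and $\chi(T_j)=\chi(U_j)$.

Each $\pi_1U_j$ with $j\geq1$ has cyclic image in $\pi_1P=F$. Homotopic embeddings of graphs in a $4$-manifold are isotopic. So an ambient isotopy of $P$ moves the $U_j\times I$ into disjoint copies of $S^1\times B^3$. After the replacement, each copy becomes a manifold with boundary $S^1\times S^2$, Euler characteristic zero, and fundamental group $\Z$ generated by the boundary.

Capping such a manifold with $S^2\times D^2$ exhibits it as the exterior of a $2$-knot in $S^4$ with group $\Z$. This knot is trivial~\cite[Theorem 11.7A]{FQ}, so the manifold is homeomorphic to $S^1\times B^3$. The homeomorphism can be taken rel boundary, since every homeomorphism of $S^1\times S^2$ extends.

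Thus $P_*\cong P$ rel boundary, and $R_*\cong N_*\cup_{U_0}(U_0\times I)\cong N_*$ rel boundary. \qed

\subsection{Proofs of Theorems~\ref{thm:exist} and~\ref{thm:unique}}

Apply Theorem~\ref{thm:main}(a) to the manifold $Z_3$ of Theorem~\ref{thm:input}, with the lifted hyperbolic family. Suppose that the resulting knot is homotopy-ribbon in a homology ball. Then $S_3$ bounds a manifold $X'$ with the same fundamental group as $Z_3$, compatibly with the boundary, and with $\chi(X')=1-\operatorname{rank}\pi_1Z_3$. By Lemma~\ref{lem:acyclic}, $X'$ is aspherical. It is then a marked filling of $S_3$, a contradiction. This proves Theorem~\ref{thm:exist}.

Theorem~\ref{thm:unique} follows by applying Theorem~\ref{thm:main}(b) to the pair in Corollary~\ref{cor:input}. \qed

\section{Further questions and closing comments}\label{sec:questions}

\begin{question}
Is the knot of Theorem~\ref{thm:exist} topologically slice?
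\end{question}

By Corollary~\ref{cor:dichotomy}, either answer would settle a well-known problem. Our proof uses the homotopy-ribbon hypothesis through Lemma~\ref{lem:group}. For a general slice disk, we do not know that a finite index subgroup of the disk group retracts onto $F$.

The construction also gives a test case for Question~\ref{q:fiber}. In the notation of the proof of Theorem~\ref{thm:main}(b), glue $W_b$ along $M_K$ to the reverse of the cobordism $(M_Q\times I)\cup_UN_a$. The result is the exterior of a smooth homotopy-ribbon disk in $B^4$ bounded by the square knot itself.

\begin{question}
When $N$ comes from the $s$-cobordism of Corollary~\ref{cor:input}, is this disk fibered?
\end{question}

Our argument does not apply to it. The last step above relied on leaving one copy of the block exposed in the boundary, and here every copy has been capped off.

\end{document}
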